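\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Bas}{\mathcal{B}}
\newcommand{\TT}{\mathbb{R}/\mathbb{Z}}

\title{Fat attractors and non-ergodicity for Lorenz maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every critical exponent $\alpha>1$, including $\alpha=2$, we construct two contracting Lorenz maps with negative Schwarzian derivative and without homtervals. The first is infinitely renormalizable, and its Cantor attractor has positive Lebesgue measure (Theorem 1.1). The second is topologically transitive and has a wild Cantor attractor, also of positive measure (Theorem 1.2). Neither map has an ergodic component of positive measure (Theorem 1.3). Thus three basic theorems on the measurable dynamics of unimodal maps fail for Lorenz maps. The construction resembles the continued fraction combinatorics of Bogdanov and Bufetov \cite{BB}, with rapidly growing partial quotients.
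\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\emph{Contracting Lorenz maps} are the one-dimensional models of flows in which both separatrices of a dissipative saddle return to its neighbourhood \cite{R,MM}. The standard family with exponent $\alpha>1$ acts on $[-1,1]\setminus\{0\}$ by
\begin{equation}\label{eq:family}
f_t(x)=\begin{cases}u-(1+u)|x|^\alpha,&x<0,\\ v+(1-v)x^\alpha,&x>0,\end{cases}
\qquad t=(u,v)\in[0,1]\times[-1,0].
\end{equation}
Both branches increase and have negative Schwarzian derivative. There are two critical orbits, those of $0^-$ and $0^+$, and the \emph{core} $[v,u]$ is forward invariant. A \emph{homterval} is an open interval no point of which is ever mapped to $0$. A map without homtervals has neither periodic attractors nor wandering intervals.

For a unimodal map with negative Schwarzian derivative, a non-flat critical point and no periodic attractor, typical orbits are described by three theorems.
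\begin{itemize}
\item[(Z)] A Cantor attractor has Lebesgue measure zero (Blokh and Lyubich \cite{BL1}, Martens \cite{Ma}).
\item[(W)] If the critical order is at most $2$, there is no \emph{wild attractor}, that is, no Cantor set attracting almost every point of a transitive cycle of intervals (Lyubich \cite{L}, Shen \cite{Sh}). This answers a question of Milnor \cite{Mi}. For large orders wild attractors exist \cite{BKNS}.
\item[(E)] The map is ergodic with respect to Lebesgue measure (Blokh and Lyubich \cite{BL2}).
\end{itemize}
A smooth multimodal map with non-flat critical points can be transitive without being ergodic \cite{vS}. Outside the basins of periodic attractors it still has only finitely many ergodic components, and its minimal sets have measure zero \cite{vSV}.

Less is known for Lorenz maps. St.~Pierre \cite{StP} and Brand\~ao, Palis and Pinheiro \cite{BPP} showed that in the absence of periodic attractors almost all points have the same $\omega$-limit set. As is stressed in \cite{BPP}, this is proved without a decomposition into ergodic components. Martens and Winckler proved (Z) for a class of infinitely renormalizable maps with a priori bounds \cite{MW1}, and showed that such bounds can fail \cite{MW2}. Wild attractors are known for large $\alpha$, because symmetric Lorenz maps cover unimodal ones \cite{Br}.

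This leaves the problem whether (Z), (W) and (E) hold for Lorenz maps. For (E) one must exclude homtervals, since the wandering intervals of Cherry maps are a trivial obstruction. To our knowledge none of the three questions has been settled. We answer all of them in the negative, for every exponent. Write $\Lambda$ for the closure of the orbit of $0^+$ and $|X|$ for the Lebesgue measure of $X$.

\begin{thm}[Solenoid of positive measure]\label{thm:solenoid}
Let $\alpha>1$ and $0<\varepsilon<1$. There is $t\in(1-\varepsilon,1)\times(-\varepsilon,0)$ such that $f_t$ is infinitely renormalizable and has no homtervals, $\Lambda$ is a minimal Cantor set, $\omega(x)=\Lambda$ for almost every $x$, and
$$|\Lambda|>1-\varepsilon.$$
\end{thm}

\begin{thm}[Wild attractor]\label{thm:wild}
Let $\alpha>1$ and $0<\varepsilon<1$. There is $t\in(1-\varepsilon,1)\times(-\varepsilon,0)$ such that $f_t$ has no homtervals and the following hold.
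\begin{enumerate}
\item The forward images of every open interval cover $(v,u)$. In particular, $\omega(x)=[v,u]$ for a residual set of points $x$.
\item $\Lambda$ is a Cantor set, $\omega(x)=\Lambda$ for almost every $x$, and $|\Lambda|>1-\varepsilon$.
\end{enumerate}
\end{thm}

The same maps have a measurable first integral.

\begin{thm}[Non-ergodicity]\label{thm:nonergodic}
The maps in Theorems~\ref{thm:solenoid} and~\ref{thm:wild} can be chosen, together with a sequence $r_n\to0$, so that the following holds. Let $R_n(x)$ be the first point of the orbit of $x$ in $(0,r_n)$. The limit
$$\Theta(x)=\lim_{n\to\infty}\Big(\log_\alpha\log\frac1{R_n(x)}\ \bmod 1\Big)\in\TT$$
exists almost everywhere, $\Theta\circ f_t=\Theta$, and every level set of $\Theta$ has measure zero. Consequently, every invariant set of positive measure splits into two invariant sets of positive measure.
\end{thm}

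\begin{remark}
The combinatorics of our examples is unbounded, and we give no estimate of its growth. The theorems say nothing about bounded combinatorics or about typical parameters.
\end{remark}

A related construction is that of Bogdanov and Bufetov \cite{BB}, who generalized the Fibonacci map of Lyubich and Milnor \cite{LM}. They impose the recursion $q_{n+1}=a_{n+1}q_n+q_{n-1}$ of a circle rotation, with freely chosen entries, on the critical orbit of a non-invertible map, and they recover the geometry by the chain rule along the blocks of this recursion. A large entry produces a long run of one return branch, along which the scaling ratios are successive squares. For slowly growing entries they obtain post-critical sets of dimension zero. Our construction has similar runs, but very long ones, and it produces post-critical sets of almost full length. No theorem of \cite{BB} is needed in the proofs.

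In Section~\ref{sec:corners} we define \emph{corners}. At a corner, $0^+$ is periodic and $0^-$ lands on the boundary $P$ of its immediate basin $(0,P)$. The return branch $B$ acts on the basin like $x\mapsto x^\alpha$, so each attracted point has a \emph{phase}, roughly $\log_\alpha\log(1/x)\bmod1$. We move $B(0^+)$ to $-\delta$ and close the orbit again by the left branch $A$ and a run of length $a$. This gives a new corner, with return branch $B^aAB$.

Sections~\ref{sec:bounds} and~\ref{sec:asymptotics} contain the main estimate. The passage from $-\delta$ to the unit scale expands by $1/\delta$, and the descent through successive $\alpha$-th powers cancels this expansion up to a power of $\log(1/\delta)$. Hence the new basin inherits the old one, together with its phases, except near one phase which we may choose. For a unimodal map this step is impossible, because $-\delta$ would follow the same critical orbit as $0^+$. In Section~\ref{sec:cascade} we repeat the step infinitely often, choosing the exceptional phases so that every interval is cut. Sections~\ref{sec:renorm} and~\ref{sec:wild} treat two itineraries of $0^-$, which give Theorems~\ref{thm:solenoid} and~\ref{thm:wild}.

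Other ingredients also have precedents. Successive perturbations with a summable loss of measure form the Douady--Buff--Ch\'eritat strategy for Julia sets of positive area \cite{BC}. Long stays near repelling orbits were used by Hofbauer and Keller \cite{HK}. The double logarithm is a standard coordinate near a separatrix loop, see \cite{IKS}.

\section{Corners and their successors}\label{sec:corners}

We usually omit $t$ from the notation, and write compositions as products. A \emph{preimage of $0$} is a point $x$ with $f^k(x)=0$ for some $k\ge0$. If an open interval contains one, it still does for all nearby parameters. The sign $\asymp$ means equality up to a factor bounded away from $0$ and $\infty$. Near $t=(1,0)$ we use \eqref{eq:family} slightly outside the stated ranges of $t$ and $x$.

Call $f^k$ \emph{regular} on a compact interval $T$ if $0$ is not interior to $T$ and lies in none of $f(T),\dots,f^{k-1}(T)$. If $0$ is an endpoint of $T$, the one-sided value is used there. Regularity is an open condition on $t$. If $B=f^p$ is regular on $[0,c]$, then $B(x)=H(x^\alpha)$, where $H$ is analytic jointly in its argument and in $t$, and $H'>0$. The same applies to $A=f^q$ regular on $[-\eta,0]$. Thus, locally uniformly in $t$,
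\begin{equation}\label{eq:power}
B(x)-B(0)\asymp x^\alpha\asymp xB'(x),\qquad A'(x)\asymp|x|^{\alpha-1}.
\end{equation}
Given such branches, put
$$\delta=-B(0),\qquad w=A(0),\qquad\tau=u-v.$$
Let $D=-\partial_u-\partial_v$. Since $Df(x)=|x|^\alpha-1<0$ on $(-1,1)$ and the branches increase, $D$ is negative on every regular iterate along an orbit in $(-1,1)$. In particular $D\delta>0$. So $(\delta,\tau)$ are local analytic coordinates, and increasing $\delta$ with $\tau$ fixed lowers both $A$ and $B$.

\begin{defn}[Corner]\label{defn:corner}
Let $t_*$ be either $(1,0)$ or an interior point of the parameter square. We call $t_*$ a \emph{corner} with data $(A,B,P)$ if at $t_*$:
\begin{enumerate}
\item $A=f^q$ is regular on some $[-\eta,0]$, and $B=f^p$ is regular on some $[0,c]$ with $c>P>0$;
\item $B(0)=0$, $B(x)<x$ on $(0,P)$, $B(P)=P$ and $\mu:=B'(P)>1$;
\item $w=P$;
\item along the curve $\delta=0$, the function $w-P$ has an isolated zero at $t_*$ and changes sign there.
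\end{enumerate}
Here and below $P=P(t)$ is the continuation of the repelling fixed point of $B$.
\end{defn}

The parameter $(1,0)$ is a corner with $p=q=1$, $B(x)=x^\alpha$ and $P=1$. For any corner $DP\ge0$, because $DB(P)\le0$ and $\mu>1$. At a corner let
$$\Omega=\bigcup_{i=0}^{p-1}f^i\big((0,P)\big),\qquad \Bas=\{x\in(-1,1):f^k(x)\in(0,P)\text{ for some }k\ge0\}.$$
Both sets are open and forward invariant, and they contain no preimage of $0$.

We will often use the following telescoping estimate:
\begin{equation}\label{eq:telescope}
|\ell_{i+1}-\alpha\ell_i|\le C\ \text{ for }k\le i<j
\quad\Longrightarrow\quad
|\alpha^{-j}\ell_j-\alpha^{-k}\ell_k|\le\frac{C\alpha^{-k}}{\alpha-1}.
\end{equation}

\begin{lmm}[Phase]\label{lmm:phase}
At a corner, $\Bas$ has full measure. The limit
$$b(x)=\lim_{j\to\infty}\alpha^{-j}\log\frac1{B^j(x)}$$
is continuous, positive and strictly decreasing on $(0,P)$, and $b(x)=\log(1/x)+O(1)$. The function $\theta=\log_\alpha b\bmod1$ extends to a continuous $f$-invariant function $\theta:\Bas\to\TT$ whose level sets are countable.
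\end{lmm}
\begin{proof}
For small $\eta$ we have $A((-\eta,0))\subset(0,P)$. So a point outside $\Bas$ is either a preimage of $0$ or belongs to the compact invariant set $X$ of points that never visit $(-\eta,P)$. By Lemma~\ref{lmm:singer}, all periodic orbits in $X$ are repelling. By Lemma~\ref{lmm:mane}, $|X|=0$.

Since $B(x)\asymp x^\alpha$, estimate \eqref{eq:telescope} shows that the limit is uniform and differs from $\log(1/x)$ by a bounded amount. Clearly $b\circ B=\alpha b$. As $B^j(x)\to0$, it follows that $b>0$. Near $0$ the quantity $xB'(x)/B(x)$ is close to $\alpha>1$. Hence for $x<y$ we have $\log(B^j(y)/B^j(x))\to\infty$, which gives $b(x)>b(y)$.

The first return time of $(0,P)$ to itself is $p$. Indeed, for $0<i<p$ the points of $f^i((0,P))$ converge under $f^p$ to $f^i(0^+)\ne0$. So $\theta$ extends to $\Bas$ by invariance. The extension is continuous and locally injective.
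\end{proof}

Fix a corner $t_*$ and consider nearby parameters with $\delta>0$. Then still $B(x)<x$ on $(0,P)$. This follows from \eqref{eq:power} near $0$, from $B'>1$ near $P$, and from compactness in between. Since $B$ maps $(0,P)$ onto $(-\delta,P)$, the points
$$z_j=B^{-j}(0),\qquad 0=z_0<z_1<z_2<\dots,$$
are defined and tend to $P$. The convergence is uniform when $\delta$ is bounded away from $0$. Also $z_1\asymp\delta^{1/\alpha}$ and $Dz_j\ge0$.

\begin{lmm}[Closing the orbit of $0^+$]\label{lmm:arc}
There are arbitrarily small rectangles $\Pi=\{0<\delta\le\delta_0,\ |\tau-\tau_*|\le\tau_0\}$ such that for all large $a$ the set
$$\{t\in\Pi:\ A(-\delta)=z_a\}$$
is a compact analytic arc, with $w<z_{a+1}$ at one end and $w>2P-z_a$ at the other.
\end{lmm}
\begin{proof}
Fix a small $\delta_0$. At $(\delta_0,\tau_*)$ we have $A(-\delta_0)<w\le w(t_*)=P(t_*)\le P$. Choose $\tau_0$ so small that $A(-\delta_0)<P$ on the whole side $\delta=\delta_0$, and that $t_*$ is the only zero of $w-P$ on the side $\delta=0$.

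The function $F_a=A(-\delta)-z_a$ satisfies $DF_a<0$. It tends to $w>0$ as $\delta\to0$, and for large $a$ it is negative on the side $\delta=\delta_0$. So its zero set is an analytic graph $\delta=\delta_a(\tau)$. Label the endpoints $\tau_\pm$ of the range of $\tau$ according to the sign of $w-P$ at $(0,\tau_\pm)$.

On the side $\tau=\tau_-$ we have $A(-\delta)<w<P$ by monotonicity. For each fixed $\delta>0$, therefore, $F_a<0$ for large $a$. So $\delta_a(\tau_-)\to0$. At this end of the arc both $w$ and $z_a=A(-\delta)$ tend to $w(0,\tau_-)$, a point of $(0,P)$. It follows that $B(w)<z_a$ for large $a$, that is, $w<z_{a+1}$.

On the side $\tau=\tau_+$ we have $A(-\delta)>P$ for small $\delta$, so $\delta_a(\tau_+)$ stays away from $0$. At this end $P-z_a\to0$, while $w-z_a=A(0)-A(-\delta)$ stays away from $0$. Hence $w-z_a>2(P-z_a)$ for large $a$.
\end{proof}

Fix such a rectangle, inside the open parameter square if $t_*\neq(1,0)$. Let $\Gamma_a$ be the maximal subarc that contains the end $\tau=\tau_+$ and on which $w\ge z_{a+1}$. At its other end $w=z_{a+1}$. On $\Gamma_a$ define $c_a\in(0,z_1]$ by $AB(c_a)=z_{a+1}$. The iterate
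$$\hat B=B^aAB$$
maps $(0,c_a)$ increasingly onto $(0,z_1)$, and it is regular on $[0,c]$ for every $c<c_a$.

\begin{lmm}\label{lmm:newP}
For $t\in\Gamma_a$ the map $\hat B$ has exactly one fixed point $\hat P$ in $(0,c_a)$. It is repelling and depends analytically on $t$. Moreover, $\hat B(x)<x$ on $(0,\hat P)$ and $\hat B(x)>x$ on $(\hat P,c_a)$.
\end{lmm}
\begin{proof}
Near $0$ we have $\hat B(x)<x$ and $\hat B'(x)<1$. Just to the left of $c_a$ we have $\hat B(x)>x$. This is clear if $c_a<z_1$, and if $c_a=z_1$ it holds because $\hat B'(x)\to0$ as $x\to c_a$. By the minimum principle, the set $\{\hat B'\ge1\}$ is an interval, and $\hat B'>1$ in its interior. So $\hat B(x)-x$ first decreases, then increases, and then possibly decreases again while staying positive. It has a single zero, which is simple.
\end{proof}

Put $\zeta_j=B^{-j}(\hat P)$, so that $z_j<\zeta_j<z_{j+1}$. It remains to send $0^-$ to $\hat P$.

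\begin{defn}[Target]
A \emph{target} is a continuous function $y$ on $\Gamma_a$ such that
$$z_{a+1}<y\le2P-z_a$$
and $f^m(y)=\hat P$ for some fixed $m$, along an orbit that avoids $0$. If $t_*=(1,0)$, we also require $y<1$.
\end{defn}

For instance, $\zeta_{a+1}$ and $\zeta_{a+2}$ are targets. By the implicit function theorem, every target is analytic.

\begin{lmm}[Successors]\label{lmm:successor}
For every target $y$ there is a parameter in $\Gamma_a$ at which $w=y$ and which is a corner with data $(\hat A,\hat B,\hat P)$, where $\hat A=f^mA$.
\end{lmm}
\begin{proof}
The analytic function $w-y$ has opposite signs at the ends of $\Gamma_a$. So it has an isolated zero at which it changes sign. This parameter is interior to the square, and conditions (1)--(3) of Definition~\ref{defn:corner} hold by Lemma~\ref{lmm:newP}. Near it, $\Gamma_a$ is the curve $\hat B(0)=0$. On this curve $\hat A(0)-\hat P=f^m(w)-f^m(y)$ has the sign of $w-y$, which gives (4).
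\end{proof}

We call such a corner a \emph{successor of order $a$}. Its return times satisfy
\begin{equation}\label{eq:times}
\hat p=(a+1)p+q,\qquad\hat q>q.
\end{equation}

\section{A priori bounds}\label{sec:bounds}

In this section and the next we fix a corner $t_*$ and, for each large $a$, a successor $t_a$ of order $a$. The targets are arbitrary. The objects $A,B,P,\delta,z_j$ are evaluated at $t_a$, while $\mu,b,\theta,\Omega,\Bas$ belong to $t_*$. The analogues of the last four for $t_a$ carry the index $a$. All constants are independent of $a$. Put
$$L=\log(1/\delta).$$

\begin{lmm}\label{lmm:converge}
As $a\to\infty$ we have $t_a\to t_*$ and $P-z_a\asymp\delta^\alpha$.
\end{lmm}
\begin{proof}
By the definition of a target and by \eqref{eq:power},
\begin{equation}\label{eq:sandwich}
z_{a+1}-z_a\le w-z_a\le2(P-z_a),\qquad w-z_a=A(0)-A(-\delta)\asymp\delta^\alpha.
\end{equation}
If $\delta$ stayed away from $0$ along a subsequence, then $P-z_a$ would tend to $0$, contradicting \eqref{eq:sandwich}. So $\delta\to0$. Let $t'$ be a limit point of $t_a$. Along the corresponding subsequence both $z_{a+1}$ and $z_a=B(z_{a+1})$ tend to $w(t')>0$. Hence $w(t')$ is a fixed point of $B$ in $(0,P(t')]$, that is, $w(t')=P(t')$. By the choice of $\Pi$ we get $t'=t_*$. Now $z_a$ is close to the repelling point $P$, so $z_{a+1}-z_a\asymp P-z_a$, and \eqref{eq:sandwich} gives the second claim.
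\end{proof}

Let $k=k(a)$ be the first index with $z_k\ge P(t_*)/2$. Then $z_k$ stays in a compact subinterval of $(0,P(t_*))$. The index $k$ splits the run $z_a\mapsto\dots\mapsto z_1\mapsto0$ into a slow escape from $P$ and a fast descent to $0$.

\begin{lmm}\label{lmm:run}
The following statements hold.
\begin{enumerate}
\item $B(x)\asymp x^\alpha$ and $xB'(x)/B(x)\asymp1$ on $[z_2,P]$.
\item $k=O(\log L)$.
\item The map $B^{a-k}:[z_a,P]\to[z_k,P]$ has bounded distortion.
\item $L/a\to(\log\mu)/\alpha$.
\end{enumerate}
\end{lmm}
\begin{proof}
On $[z_2,P]$ we have $B(x)\ge z_1\ge\delta$, so $B(x)\asymp B(x)+\delta$. Now (1) follows from \eqref{eq:power}.

By (1), $\log(1/z_{i+1})\le\alpha^{-1}\log(1/z_i)+O(1)$ for $i\ge1$, and $\log(1/z_1)\le L$. So $z_i$ exceeds a fixed positive constant for some $i=O(\log L)$. A bounded number of further steps leads to $z_k$, because $x-B(x)$ is bounded below by a positive constant on each compact subinterval of $(0,P(t_*))$. This proves (2).

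By compactness, $(P-B(x))/(P-x)$ exceeds a constant larger than $1$ on $[z_k,P)$. So the lengths of the intervals $[z_i,P]$, $k\le i\le a$, decrease geometrically. Since $\log B'$ is uniformly Lipschitz on $[z_k,P]$, we get (3).

The ratio $(P-z_i)/(P-z_{i+1})$ is a value of $B'$ on $[z_{i+1},P]$. It is bounded for $i\ge k$, and it tends to $\mu$ as $a$ and $i-k$ tend to infinity. Therefore
$$(a-k)(\log\mu+o(1))=\log\frac{P-z_k}{P-z_a}=\alpha L+O(1).$$
Together with (2) this gives (4).
\end{proof}

\section{Asymptotics and persistence of the phase}\label{sec:asymptotics}

The next lemma is the cancellation on which the paper rests.

\begin{lmm}[The new return branch]\label{lmm:main}
Fix $\lambda>1/\alpha$. There is $C$ such that for all large $a$,
$$L^{-C}x^\alpha\le\hat B(x)\le L^Cx^\alpha\qquad\text{for }0<x\le\delta^\lambda.$$
Moreover, $\delta^\lambda<\hat P$, and $b_a(x)=\log(1/x)+O(\log L)$ on $(0,\delta^\lambda]$.
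\end{lmm}
\begin{proof}
Put $\rho=x^\alpha/\delta\le\delta^{\alpha\lambda-1}$. We follow $x$ through the blocks of $\hat B=B\circ B^{k-1}\circ B^{a-k}\circ A\circ B$. By \eqref{eq:power}, $B(x)+\delta\asymp\rho\delta$. As $\rho\to0$, we have $A'\asymp\delta^{\alpha-1}$ on $[-\delta,B(x)]$. So by Lemma~\ref{lmm:converge},
$$AB(x)-z_a\asymp\rho\delta^\alpha\asymp\rho\,(P-z_a).$$
By Lemma~\ref{lmm:run}(3), the point $x'=B^{a-k}AB(x)$ satisfies $\log(x'/z_k)\asymp\rho$. By Lemma~\ref{lmm:run}(1), each of the next $k-1$ steps changes logarithmic distances by a bounded factor. Hence
$$s:=\log\frac{B^{k-1}(x')}{z_1}=\rho\,e^{O(k)}=\rho\,L^{O(1)},$$
and in particular $s\to0$. Finally,
$$\hat B(x)=B(z_1e^s)-B(z_1)\asymp z_1^\alpha s\asymp\delta s=x^\alpha L^{O(1)}.$$

Since $L^C\delta^{\lambda(\alpha-1)}\to0$, we have $\hat B(x)<x$ on $(0,\delta^\lambda]$. So this interval is invariant and lies in $(0,\hat P)$. The formula for $b_a$ follows from \eqref{eq:telescope} with the constant $C\log L$.
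\end{proof}

\begin{lmm}[Descent]\label{lmm:descent}
Suppose that, along a subsequence, $x_a\to x\in(0,P(t_*))$ and that integers $j=j(a)$ satisfy $\alpha^jb(x)/L\to\lambda\in(0,1)$. Then for large $a$ the points $B^i(x_a)$, $i\le j$, lie in $(0,P)$, and
$$B^j(x_a)=\delta^{\lambda+o(1)}.$$
\end{lmm}
\begin{proof}
Put $\ell_i=\log(1/B^i(x_a))$. By \eqref{eq:power} there is $C$ with the following property: if $\alpha\ell_i\le L-C$, then $B^{i+1}(x_a)>0$ and $|\ell_{i+1}-\alpha\ell_i|\le C$.

Take $\kappa>0$ with $(1+\kappa)\lambda<1$. Fix $i_0$ so large that $C\alpha^{-i_0}/(\alpha-1)<\kappa b(x)/2$, and that $|\alpha^{-i_0}\ell_{i_0}-b(x)|<\kappa b(x)/2$ for all large $a$. This is possible because $t_a\to t_*$. We claim that
$$|\alpha^{-i}\ell_i-b(x)|<\kappa b(x)\qquad\text{for }i_0\le i\le j.$$
Indeed, at any index $i<j$ where this holds, $\alpha\ell_i\le(1+\kappa)\alpha^jb(x)\le L-C$. So the claim follows by induction from \eqref{eq:telescope}. Since $\kappa$ is arbitrarily small, the lemma is proved.
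\end{proof}

\begin{lmm}[Persistence of the phase]\label{lmm:persist}
For every $\gamma\in\TT$ there is a subsequence of orders $a$ along which the following hold.
\begin{enumerate}
\item Every compact set $K\subset\Bas\setminus\theta^{-1}(\gamma)$ is eventually contained in $\Bas_a$, and $\theta_a\to\theta$ uniformly on $K$.
\item If in addition $K\subset\Omega$, then eventually $K\subset\Omega_a$.
\item Every open interval that meets $\theta^{-1}(\gamma)$ eventually contains a preimage of $0$ under $f_{t_a}$.
\end{enumerate}
\end{lmm}
\begin{proof}
By Lemma~\ref{lmm:run}(4), $\log_\alpha L=\log_\alpha a+\mathrm{const}+o(1)$. This sequence tends to infinity and its increments tend to zero. So we can pass to a subsequence with $\log_\alpha L\to\gamma$ in $\TT$.

Let $x_a\to x\in(0,P(t_*))$ with $\theta(x)\ne\gamma$. There is $\lambda\in(1/\alpha,1)$ with $\log_\alpha\lambda=\theta(x)-\gamma$ in $\TT$. Then there are integers $j=O(\log L)$ with $\alpha^jb(x)/L\to\lambda$. By Lemma~\ref{lmm:descent}, $B^j(x_a)=\delta^{\lambda+o(1)}$. Apply Lemma~\ref{lmm:main} with an exponent between $1/\alpha$ and $\lambda$. It shows that $B^j(x_a)\in(0,\hat P)$ and that, in $\TT$,
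$$\theta_a(x_a)=\theta_a(B^j(x_a))=\log_\alpha\big((\lambda+o(1))L\big)\longrightarrow\log_\alpha\lambda+\gamma=\theta(x).$$
Moreover $j\le a$, so
$$x_a\in(z_j,\zeta_j)=B^{a-j}AB\big((0,\hat P)\big)\subset\Omega_a.$$

Any point of $\Bas$ is mapped into $(0,P(t_*))$ by a fixed iterate. Any point of $\Omega$ is the image of a point of $(0,P(t_*))$ under a fixed iterate. These iterates are local diffeomorphisms depending continuously on $t$. So the conclusion about phases extends to all sequences $x_a\to x\in\Bas\setminus\theta^{-1}(\gamma)$, and the inclusion $x_a\in\Omega_a$ extends to those with $x\in\Omega$. By compactness, this proves (1) and (2).

For the same reason, it suffices to prove (3) for a short interval $[x',x'']\subset(0,P(t_*))$ with an interior point $x$ of phase $\gamma$. Choose $j$ so that $\alpha^jb(x)/L\to1/\alpha$. As $b$ is strictly decreasing, Lemma~\ref{lmm:descent} gives
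$$B^j(x')=\delta^{\lambda'+o(1)},\qquad B^j(x'')=\delta^{\lambda''+o(1)},\qquad\lambda''<1/\alpha<\lambda'<1.$$
Thus $z_1\asymp\delta^{1/\alpha}$ lies between these two points, and $z_{j+1}\in(x',x'')$.
\end{proof}

\section{Infinite cascades of corners}\label{sec:cascade}

We now construct corners $t^0=(1,0),t^1,t^2,\dots$, each a successor of the previous one. Objects attached to $t^n$ carry the index $n$. The targets will be specified in the next two sections, and nothing in this section depends on them.

Fix $\varepsilon$. Let $I_0,I_1,\dots$ enumerate the open subintervals of $(-1,1)$ with rational endpoints. Put $E_{-1}=[\varepsilon/4,1-\varepsilon/4]\subset\Omega_0$ and $\eta_{-1}=1/4$. Suppose that $t^n$ and a compact set $E_{n-1}\subset\Omega_n$ are given. Using Lemma~\ref{lmm:phase}, choose in turn:
\begin{itemize}
\item a phase $\gamma_n\in\theta_n(I_n\cap\Bas_n)$;
\item a compact set $K_n\subset\Bas_n\setminus\theta_n^{-1}(\gamma_n)$ with $|[-1,1]\setminus K_n|<2^{-n-2}\varepsilon$;
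\item a number $0<\eta_n\le\eta_{n-1}/2$ such that $|\theta_n^{-1}(J)|<2^{-n}$ for every closed arc $J$ of length $4\eta_n$;
\item a number $0<r_n<\min(2^{-n},P_n)/2$ such that $\log_\alpha\log(1/x)$ is within $2^{-n}$ of $\theta_n(x)$ in $\TT$ for all $x\in(0,2r_n)$.
\end{itemize}
Put $E_n=E_{n-1}\cap K_n$. Next choose a closed neighbourhood $N_n$ of $t^n$, of diameter less than $2^{-n}\varepsilon$. For $n\ge1$ it is to lie in the interior of $N_{n-1}$ and in the open parameter square. We take it so small that for all $t\in N_n$:
\begin{enumerate}
\item[(a)] $A_n$ and $B_n$ are regular, $w_n>0$, and the points $w_n$, $P_n$ and $f^i(0^+)$, $i\le p_n$, differ from their values at $t^n$ by less than $2^{-n}$;
\item[(b)] for $x\in K_n$ the first entry $R_n(x)$ into $(0,r_n)$ exists, and $\log_\alpha\log(1/R_n(x))$ is within $2^{1-n}$ of $\theta_n(x)$;
\item[(c)] if $n\ge1$, then $\delta_{n-1}>0$ and $I_{n-1}$ contains a preimage of $0$.
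\end{enumerate}
To obtain (b), note that at $t^n$ all points of $K_n$ enter $(0,r_n/2)$ within a bounded time, and that during this time their orbits stay away from $0$. For $t$ near $t^n$ the orbits are uniformly close to these. So they enter $(0,r_n)$, and at the moment of first entry the unperturbed orbit lies in $(0,2r_n)$ and has phase $\theta_n(x)$. Condition (c) is open, and it holds at $t^n$ by the previous step.

Finally, by Lemmas~\ref{lmm:converge} and~\ref{lmm:persist} with $\gamma=\gamma_n$, choose a successor $t^{n+1}$ in the interior of $N_n$ such that
\begin{equation}\label{eq:step}
K_n\subset\Bas_{n+1},\qquad\operatorname{dist}(\theta_{n+1},\theta_n)<\eta_n\text{ on }K_n,\qquad E_n\subset\Omega_{n+1}.
\end{equation}
We also require that $I_n$ contain a preimage of $0$ and that $P_{n+1}<2^{-n-1}$. The latter is possible since $\hat P<z_1\to0$.

The neighbourhoods $N_n$ shrink to a parameter $t\in(1-\varepsilon,1)\times(-\varepsilon,0)$, the \emph{limit of the cascade}. The orders may be taken as large, and the neighbourhoods as small, as we please. In particular, at each step we may impose on $t$ finitely many further open conditions satisfied by $t^n$.

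\begin{thm}[Limit of a cascade]\label{thm:limit}
Let $t$ be the limit of a cascade and $f=f_t$.
\begin{enumerate}
\item $f$ has no homtervals.
\item $\Lambda=\omega(0^+)=\omega(0^-)$, and this set is perfect.
\item $|\Lambda|>1-\varepsilon$.
\item The conclusion of Theorem~\ref{thm:nonergodic} holds.
\item $\omega(x)=\Lambda$ for almost every $x$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) By (c), every $I_n$ contains a preimage of $0$.

(2) By \eqref{eq:times} and (a), neither critical orbit ever hits $0$. The points $f^{p_n}(0^+)=-\delta_n$ tend to $0$ from the left, and the points $f^{q_n}(0^-)=w_n$ tend to $0$ from the right. By one-sided continuity, each critical orbit is contained in the $\omega$-limit set of the other. This gives the equalities. The orbit of $0^+$ is infinite and recurrent, so $\Lambda$ is perfect.

(3) The set $E=\bigcap E_n$ has measure greater than $1-\varepsilon$. We show that $E\subset\Lambda$. Let $x\in E$. Then $x\in\Omega_n$ for all $n$. So there is $i<p_n$ such that $x$ lies in $f_{t^n}^i((0,P_n))$, an interval with left endpoint $e_n=f^i_{t^n}(0^+)$. The interval $(e_n,x)$ contains no preimage of $0$ under $f_{t^n}$. By (c), it contains none of $I_0,\dots,I_{n-1}$. Hence $e_n\to x$. By (a), $e_n$ is within $2^{-n}$ of $\Lambda$, and so $x\in\Lambda$.

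(4) Almost every point belongs to one of the sets $K^m=\bigcap_{n\ge m}K_n$. By \eqref{eq:step} and (b), the limit $\Theta$ exists on $K^m$ and is within $2\eta_n$ of $\theta_n$ there, for every $n\ge m$. So a level set of $\Theta$ meets $K^m$ in measure less than $2^{-n}$ for all large $n$. Hence it is a null set. For large $n$ we have $x\notin(0,r_n)$, and then $R_n(x)=R_n(f(x))$. So $\Theta$ and its domain are invariant. An invariant set of positive measure is split by the preimage under $\Theta$ of a suitable arc.

(5) Let $X$ be the domain of $\Theta$. The orbit of a point $x\in X$ enters the core and accumulates at $0$ from the right. Hence $\Lambda\subset\omega(x)\subset[v,u]$. For $\kappa>0$ let $X_\kappa$ be the set of those $x\in X$ for which $\omega(x)$ contains a point at distance more than $2\kappa$ from $\Lambda\cup\{\pm1\}$. It suffices to show that $|X_\kappa|=0$.

Suppose not. By (4), $X_\kappa$ contains more than $1/\kappa$ disjoint invariant sets of positive measure. Let $S$ be one of them, let $x\in S$ be a density point, and let $y\in\omega(x)$ be as in the definition of $X_\kappa$. Put $V=(y-\kappa,y+\kappa)$. The interval $(y-2\kappa,y+2\kappa)$ avoids both critical orbits. So whenever $f^i(x)\in V$, it pulls back diffeomorphically along the orbit of $x$. The corresponding pull-backs of $V$ shrink to $x$ by (1), and they are mapped onto $V$ with bounded distortion by Lemma~\ref{lmm:koebe}. Hence $S$ has full measure in $V$. We obtain more than $1/\kappa$ disjoint intervals of length $2\kappa$ in $[-1,1]$, a contradiction.
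\end{proof}

\section{Renormalizations around rotation cycles}\label{sec:renorm}

Following \cite{MM}, we call $f$ \emph{renormalizable} on a proper subinterval $(Q,P)\ni0$ if the first return map to it consists of two continuous branches, defined on $(Q,0)$ and $(0,P)$, which fix $Q$ and $P$ respectively.

\begin{proof}[Proof of Theorem~\ref{thm:solenoid}]
At every step use the target $\zeta_{a+1}$, where $a=a_n$ is the order of $t^{n+1}$. Then
$$B_{n+1}=B_n^aA_nB_n,\qquad A_{n+1}=B_n^{a+1}A_n.$$
Put $Q_0=-1$ and $Q_{n+1}=B_n(P_{n+1})$. The pair $(A_n,B_n)$ has the cycle
$$P_{n+1}\mapsto Q_{n+1}\mapsto\zeta_a\mapsto\dots\mapsto\zeta_1\mapsto\zeta_0=P_{n+1},$$
which is ordered like an orbit of the rotation by $-1/(a+2)$. For large $a$, the parameter $t^{n+1}$ satisfies
\begin{equation}\label{eq:order}
Q_n<-\delta_n<Q_{n+1}<0<P_{n+1}<B_n^{a-1}A_n(-\delta_n),\qquad w_n<P_n,
\end{equation}
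because there $B_n^{a-1}A_n(-\delta_n)=z_1$. We impose these open conditions on the limit $t$ of the cascade.

We claim that at $t$ the first return map to $(Q_n,P_n)$ is the pair $(A_n,B_n)$. This is trivial for $n=0$. Assume it for $n$, and iterate this pair. The interval $(0,P_{n+1})$ is mapped onto $(-\delta_n,Q_{n+1})$. By \eqref{eq:order}, its next $a$ images lie to the right of $P_{n+1}$, and the following one is $(-\delta_{n+1},P_{n+1})$. The first $a+1$ images of $(Q_{n+1},0)$ have left endpoints $\zeta_a,\dots,\zeta_0$, and the following one is $(Q_{n+1},w_{n+1})$. By \eqref{eq:order} for $n+1$, both final intervals lie in $(Q_{n+1},P_{n+1})$. The claim follows, and $f$ is infinitely renormalizable.

The intervals $[Q_n,P_n]$ shrink to $0$. The orbit of $0^+$ visits each of them with bounded gaps. So every orbit in $\Lambda$ either hits $0$ or accumulates at $0$. By Theorem~\ref{thm:limit}(2) it is dense in $\Lambda$, if we continue it from $0$ by either critical orbit. Thus $\Lambda$ is minimal.

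If $\Lambda$ contained an interval, then by invariance and the absence of homtervals it would contain a neighbourhood of $0$. It would then contain the periodic point $P_n$ for large $n$, contradicting minimality. So $\Lambda$ is a Cantor set. The remaining assertions are in Theorem~\ref{thm:limit}.
\end{proof}

\section{Cascades with homoclinic excursions}\label{sec:wild}

To obtain transitivity, we let the orbit of $0^-$ pass to the right of $P$ before it comes back.

\begin{defn}
A corner is \emph{homoclinic} if there is $h>P$ such that $B$ is regular on $[0,h]$, $B(x)>x$ on $(P,h]$, and $f^l(h)=P$ for some $l$, along an orbit that avoids $0$.
\end{defn}

For such a corner let $Y$ be the union of $\overline\Omega$, the orbit of $0^-$, and the orbits of the points $B^{-j}(h)$, $j\ge0$. The set $Y$ is compact, since these orbits accumulate only on the cycle of $P$. The set $Y\setminus\overline\Omega$ is countable.

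\begin{lmm}\label{lmm:homoclinic}
A successor with $w>\zeta_{a+1}$ is homoclinic, and $\hat B(x)>x$ on $(\hat P,z_1)$. If moreover $w>P$, then $\hat B(h')=P$ for some $h'\in(\hat P,z_1)$.
\end{lmm}
\begin{proof}
The map $AB$ sends $(0,z_1)$ onto $(z_a,w)$. Here, and in the statement, $\hat B$ is considered only at those points whose $AB$-image is at most $P$. It is regular on $[0,x]$ for every such $x<z_1$. We have $\hat B(x)>x$ on $(\hat P,c_a)$ by Lemma~\ref{lmm:newP}, and $\hat B(x)\ge z_1>x$ for $x\ge c_a$.

Define $\hat h\in(\hat P,z_1)$ by $AB(\hat h)=\zeta_{a+1}$. Then $\hat B(\hat h)=\zeta_1$ and $B(\zeta_1)=\hat P$, so the successor is homoclinic. If $w>P$, define $h'$ by $AB(h')=P$.
\end{proof}

A successor is always equipped with the point $\hat h$ from this proof.

\begin{lmm}\label{lmm:excursion}
A homoclinic corner $t_*\ne(1,0)$ admits targets $y>P$ for all large $a$, with the following property. The sets $Y_a$ of the corresponding successors are eventually contained in any given neighbourhood of $Y$.
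\end{lmm}
\begin{proof}
For $t$ near $t_*$, let $\psi$ be the inverse branch of $f^l$ that takes a neighbourhood of $P$ to a neighbourhood of $h$. If the rectangle $\Pi$ is small, then on $\Gamma_a$ the point $z_a=A(-\delta)$ is close to $P$, and so is $\zeta_a$. Hence $\psi(\zeta_a)$ is defined and close to $h$. The points $B^{-j}\psi(\zeta_a)$ decrease to $P$ as $j\to\infty$, uniformly on $\Gamma_a$. Since $P-z_a$ has a positive minimum on $\Gamma_a$,
$$y=B^{-j_a}\psi(\zeta_a)$$
is a target for a sufficiently large $j_a$.

By the definitions of $\hat B$, $\hat A$ and $\hat h$, the set $Y_a$ is covered by pieces of $f_{t_a}$-orbits of three kinds:
\begin{itemize}
\item pieces of length $p$ starting in $[0,P]$;
\item pieces of length $q$ starting in $[-\delta,0]$;
\item the piece from $y$ to $\zeta_a$.
\end{itemize}
As $a\to\infty$ we have $t_a\to t_*$, $\delta\to0$ and $\psi(\zeta_a)\to h$. So pieces of the first kind approach $\overline\Omega$, and those of the second kind approach the orbit of $0^-$. The points $B^{-j}\psi(\zeta_a)$ converge to $B^{-j}(h)$ uniformly in $j$, because for large $j$ both are near $P$. So the third piece approaches $Y$ as well.
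\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wild}]
At the first step use the target $\zeta_{a+2}$, and afterwards use the targets of Lemma~\ref{lmm:excursion}. By Lemma~\ref{lmm:homoclinic}, all corners $t^n$ with $n\ge1$ are homoclinic. We impose three further requirements on the cascade.

(i) In this paragraph $a$ and $z_j$ refer to the first step, where $A_0$ and $B_0$ are the branches of $f$. At $t^1$ we have $f(v)=z_a<z_{a+1}$ and $z_{a+2}<u$. Also $B_1$ maps $(0,z_1)$ onto $(0,\zeta_2)$. So there is $h_1'>P_1$ such that $B_1$ is regular on $[0,h_1']$, $B_1(x)>x$ on $(P_1,h_1']$, and $P_1<z_1<z_2<B_1(h_1')$. These conditions are open, and we impose them on the limit $t$.

(ii) For $n\ge2$, Lemma~\ref{lmm:homoclinic} gives at $t^n$ a point $h_n'>P_n$ such that $B_n$ is regular on $[0,h_n']$, $B_n(x)>x$ on $(P_n,h_n']$, and $B_n(h_n')=P_{n-1}$. Since $P_n$ is repelling, the existence of such a point is an open condition. We impose it too.

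(iii) At $t^1$ we have $\overline{\Omega_1}\cap[v,0)=[v,f(P_1)]$ with $f(P_1)<0$. So there is a closed non-degenerate interval $U\subset(v,0)$ disjoint from $Y_1$. By Lemma~\ref{lmm:excursion}, we may choose the successive orders so large that $U\cap Y_n=\emptyset$ for all $n\ge1$. We also impose $U\subset(v,0)$ on $t$.

Let $f=f_t$, and let $I$ be an open interval. As there are no homtervals, some image of $I$ contains a neighbourhood of $0$, and hence a neighbourhood of $P_n$ for large $n$. By (ii), preimages of $P_{n-1}$ accumulate at $P_n$. By descending induction, some image of $I$ contains a neighbourhood of $P_1$. By (i), further images cover in turn
$$[z_1,z_2],\qquad[0,z_1],\qquad(v,0],\qquad[z_{a+1},u).$$
The images of $[z_{a+1},z_{a+2}]$ then cover $[z_j,z_{j+1}]$ for all $j\le a$. Together these intervals cover $(v,u)$. It follows that the set of points whose orbits enter a given open subinterval of the core is open and dense. This proves (1).

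Each point of the orbit of $0^+$ under $f$ is the limit of the corresponding points for $t^n$, and these lie in $Y_n$. By (iii), $\Lambda$ avoids the interior of $U$. If $\Lambda$ contained an interval, then by (1) and invariance it would contain the core, and hence $U$. So $\Lambda$ is a Cantor set. The remaining assertions are in Theorem~\ref{thm:limit}.
\end{proof}

Both maps are limits of cascades, so Theorem~\ref{thm:nonergodic} follows from Theorem~\ref{thm:limit}(4).

\section{Appendix}

\subsection{Minimum principle and Koebe principle}

Every iterate of a map \eqref{eq:family} has negative Schwarzian derivative on each open interval of continuity. We use two standard consequences, see \cite{dMvS}.

\begin{lmm}[Minimum principle]
Let $g$ be an increasing diffeomorphism of an interval with negative Schwarzian derivative. If $x<y<z$, then $g'(y)>\min\{g'(x),g'(z)\}$.
\end{lmm}

\begin{lmm}[Koebe principle]\label{lmm:koebe}
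Let $g$ be a diffeomorphism with negative Schwarzian derivative onto $(y-2\kappa,y+2\kappa)$. Then the distortion of $g$ on $g^{-1}((y-\kappa,y+\kappa))$ is bounded by a universal constant.
\end{lmm}

\subsection{Theorems of Singer and Ma\~n\'e}

The first statement is Singer's theorem for the family \eqref{eq:family}; compare \cite{Br}.

\begin{lmm}\label{lmm:singer}
A periodic orbit that avoids $0$ and has multiplier at most $1$ attracts the orbit of $0^+$ or that of $0^-$.
\end{lmm}
\begin{proof}
The fixed points $\pm1$ are repelling. Let $x$ be a point of the given orbit, of period $n$, and let $T$ be the maximal open interval around $x$ on which $f^n$ is continuous. By the minimum principle, $(f^n)'<1$ on one component of $T\setminus\{x\}$. This component is attracted to $x$, together with its one-sided outer endpoint. That endpoint is therefore not $\pm1$, so it is a preimage of $0$.
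\end{proof}

\begin{lmm}\label{lmm:mane}
Let $X\not\ni0$ be a compact forward invariant set of a map \eqref{eq:family}. If all periodic orbits in $X$ are repelling, then $|X|=0$.
\end{lmm}

Indeed, $f$ agrees near $X$ with a $C^2$ map of the interval that has no critical point in $X$. By Ma\~n\'e's theorem $X$ is uniformly expanding, and such sets have measure zero \cite[Chapter III]{dMvS}.

\end{document}
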